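\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Q}{\mathcal Q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{Flat cones as limits of four-dimensional Ricci shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that non-flat four-dimensional Ricci shrinkers with a uniform entropy bound cannot converge to a flat cone. This removes the Harnack inequality and the bounded scalar curvature from the gap theorem of Li and Wang. The entropy bound cannot be removed: we construct complete shrinkers that approach the cones $\C^2/\Z_{k-1}$ as $k\to\infty$ and whose scalar curvature tends to zero uniformly. They disprove two conjectures of Li and Wang.
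\end{abstract}

\tableofcontents

\section{Introduction}

A complete Riemannian manifold $(M^n,g)$ with a smooth function $f$ is a Ricci shrinker if
\begin{equation}\label{shr}
Rc+\nabla^2f=\tfrac12g .
\end{equation}
We normalize $f$ by $R+|\nabla f|^2=f$ and take a minimum point $p$ of $f$ as base point. The entropy $\mu$ is then given by $e^{\mu}=\int(4\pi)^{-n/2}e^{-f}dv$. Let $\mathcal M^*(A)$ be the class of non-flat four-dimensional shrinkers with $\mu\ge-A$. By Haslhofer--M\"uller \cite{HM}, its limit points are orbifold shrinkers. The simplest orbifold shrinkers are the flat cones $\R^4/\Gamma$, where $\Gamma\subset O(4)$ is finite and acts freely on $S^3$.

Li and Wang \cite[Theorem 1.1]{LW} proved that a member of $\mathcal M^*(A)$ keeps a definite distance from all flat cones, provided that $R$ is bounded and satisfies a Harnack inequality on $B(p,1)$. The distance depends on $A$ and on the Harnack constant. They conjectured that in each dimension $n\ge4$ there is a constant $\epsilon(n)>0$ such that every non-flat shrinker has distance at least $\epsilon(n)$ from every $\R^n/\Gamma$, and has $\sup R\ge\epsilon(n)$ \cite[Conjectures 6.1 and 6.3]{LW}.

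Later work established gaps around the smooth Gaussian shrinker, see \cite{Yo,LLW,LW2,CZ}. Recently J.~Zhang \cite[Theorem 0.7]{Zh} proved a scalar curvature gap for K\"ahler--Ricci shrinkers that depends only on the dimension. In the other direction, Angenent and Knopf \cite{AK} found shrinkers of dimensions $5$ to $9$ whose asymptotic cones tend to a Ricci-flat cone, which is not flat. This paper deals with the following question.

\smallskip
\textit{Which hypotheses does the four-dimensional gap theorem need?}
\smallskip

\noindent The answer is that the entropy bound suffices and cannot be dropped.

\begin{thm}[\textbf{Gap theorem}]\label{T1}
For every $A>0$ there is $\epsilon(A)>0$ such that
\[
d_{PGH}\{(M,p,g),(\R^4/\Gamma,0,g_E)\}>\epsilon(A)
\]
for all $(M,p,g,f)\in\mathcal M^*(A)$ and all finite $\Gamma\subset O(4)$ acting freely on $S^3$.
\end{thm}

\begin{thm}[\textbf{Lower bounds for $R$ and $f$}]\label{T2}
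There is $c(A)>0$ such that every member of $\mathcal M^*(A)$ satisfies $f\ge c(A)$ and $Rf\ge c(A)$ on $M$, and $R\ge c(A)$ on $B(p,1)$.
\end{thm}

\begin{thm}[\textbf{There is no universal gap}]\label{T3}
For every large integer $k$ there is a noncompact four-dimensional Ricci shrinker $(M_k,p_k,g_k,f_k)$ with Euler characteristic $k+1$ and quadratic curvature decay. As $k\to\infty$,
\begin{itemize}
\item[(a)] $d_{PGH}\{(M_k,p_k,g_k),(\C^2/\Z_{k-1},0,g_E)\}\to0$, where $\Z_{k-1}$ acts by scalars;
\item[(b)] $0<R\le Ck^{-1/2}$ on $M_k$;
\item[(c)] $\mu=-\log k+o(1)$.
\end{itemize}
\end{thm}

\begin{cor}\label{C4}
Conjecture 6.3 of \cite{LW} is false for every $n\ge4$. Conjecture 6.1 of \cite{LW} is false whenever $4$ divides $n$.
\end{cor}

Theorems \ref{T1} and \ref{T2} rely on an inequality for trees of Ricci-flat spaces from the recent preprint \cite{O1}, quoted below as Theorem \ref{tree}. Theorem \ref{T3} and Corollary \ref{C4} are independent of that preprint.

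We outline the proofs. A shrinker near a flat cone contains a Ricci-flat ALE bubble. In the units of this bubble the soliton constant $\lambda$ is small. We show that the Ricci curvature is $O(\lambda)$ in a strong weighted norm, and that the renormalized total scalar curvature is at most $-c\lambda$. The tree inequality forbids this. The comparison of this functional with the Ricci energy, and the use of the divergence of $Rc$ to improve its decay, are adapted from the study of closed Ricci flows in \cite{O2}. Obstructions coming from the scaling of a bubble go back to \cite{Bi,BH,Oz1,DO}.

For Theorem \ref{T3} we start from the Gibbons--Hawking metric \cite{GH} with $k$ centers on a regular polygon, and insert one center of the opposite orientation in the middle. The new center attracts the others, and the attraction balances the soliton term when $\lambda$ is close to $4/k$. The main difficulty is that the topology is unbounded. We invert the linearized operator with only a logarithmic loss in $k$, by reducing it to potential theory on $\R^3$. Collapsing Gibbons--Hawking metrics were glued by Foscolo \cite{Fo}, and the interaction of oppositely oriented bubbles was used by Brendle--Kapouleas \cite{BK}. Compact Einstein four-manifolds of unbounded topology have recently been constructed, see \cite{Oz2,LS,CS}.

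Section 2 collects the results that we quote. Section 3 studies noncollapsed shrinkers near a flat cone. Section 4 builds the approximate solutions, and Section 5 deforms them into solitons. The main theorems are proved in Section 6, and Section 7 lists open questions.

\section{Preliminaries}

After rescaling, \eqref{shr} reads $Rc+\nabla^2f=\frac\lambda2g$. Put $\Delta_f=\Delta-\nabla_{\nabla f}$. It is standard that $R\ge0$, that $R>0$ unless $M$ is flat, and that
\begin{gather}
\Delta_fRc=\lambda Rc-2Rm(Rc),\qquad \Delta_fRm=\lambda Rm+Rm*Rm,\label{id1}\\
\Delta_f\nabla f=-\tfrac\lambda2\nabla f,\qquad \dv Rc=\tfrac12dR=Rc(\nabla f).\label{id2}
\end{gather}
Also $Rm(\cdot,\cdot,\cdot,\nabla f)$ is a linear expression in $\nabla Rc$. A curvature tensor on a three-dimensional space is determined by its Ricci contraction. So in dimension four, as observed in \cite{MW},
\begin{equation}\label{alg}
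|Rm|\le C\big(|Rc|+|\nabla Rc|/|\nabla f|\big).
\end{equation}

\begin{thm}[\cite{HM}; Theorem 1.2 and the neck theorem of \cite{BY}]\label{bubble}
A sequence in $\mathcal M^*(A)$ subconverges to an orbifold shrinker, smoothly away from the orbifold points. If the manifolds are oriented, a finite rooted tree of bubbles forms at each orbifold point. Each bubble is a rescaled limit, smooth away from its orbifold points, and is a non-flat Ricci-flat ALE orbifold with one end. Its children sit at its orbifold points.

Each bubble is joined to its parent, and the root to the limit, by a neck $\{r_-\le\rho\le r_+\}$. Here $\rho$ is a distance function, and $r_\pm$ are fixed multiples of the two scales. After rescaling, each annulus $\{r\le\rho\le4r\}$ in the neck is $C^\infty$-close to an annulus in a fixed flat cone, and converges to it if $r/r_-\to\infty$ and $r_+/r\to\infty$.
\end{thm}

The group of each neck is nontrivial, by Bishop--Gromov comparison on the inner bubble. We extend $\rho$ over the compact core of each bubble so that it is comparable to the scale of that bubble.

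\begin{thm}[Pseudolocality on shrinkers \cite{LW2}]\label{pseudo}
There is $\epsilon_0>0$ with the following property. Let $g(t)$, $t<1$, be the Ricci flow generated by any four-dimensional shrinker $g=g(0)$. If $B_g(q,\epsilon_0^{-1})$ is $\epsilon_0$-close in $C^2$ to a Euclidean ball, then $|Rm|(q,t)\le\epsilon_0^{-1}$ for $\frac12\le t<1$.
\end{thm}

\begin{thm}[Tree inequality {\cite[Theorem 2.2]{O1}}]\label{tree}
Fix a finite rooted tree of Ricci-flat four-dimensional spaces, each with one exterior end and one punctured end per child. Assume that all ends are modeled on flat cones, with nontrivial groups on the joined ends. Let $g_i$ be metrics on the joined manifold, with root scale $1$ and with all logarithmic neck lengths tending to infinity. Assume that $g_i$ converges after rescaling on compact subsets of every vertex.

Let $\tau$ be the logarithmic distance to the nearer end of a neck. Fix $\nu>0$ and $q>1$. Let $\eta$ equal $e^{-\nu\tau}$ on the necks, $\rho^{-q}$ on the exterior end of the root, and $1$ on the cores. Assume that $|g_i-g_E|\le C\eta$ in Cartesian charts on the necks and on that end, with $20$ scaled derivatives. Assume also that $\rho^2|Rc(g_i)|\le Cm_i\eta$ with $10$ scaled derivatives, where $m_i\to0$. Then $E(g_i)=o(m_i)$, where
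\[
E(g)=\lim_{D\to\infty}\Big(\int_{\rho<D}R\,dv-\int_{\rho=D}(\partial_bg_{ab}-\partial_ag_{bb})n^a\,dS\Big).
\]
\end{thm}

\begin{thm}[Naber {\cite[Theorem 1.2]{Na}}]\label{naber}
Let $g$ be complete with bounded curvature, and let $Z$ be a complete vector field with $2Rc+\Lie_Zg=\lambda g$, $\lambda>0$. Then $Rc+\nabla^2f=\frac\lambda2g$ for some smooth $f$.
\end{thm}

We also use two facts from analysis. The Riesz transforms are bounded on $L^2(\R^3,w\,dx)$ for every Muckenhoupt $A_2$ weight $w$, with norm controlled by the $A_2$ constant \cite{CF}. For a uniformly parabolic equation whose coefficients and right side are bounded in $L^\infty_tC^{\alpha}_x$, the interior $L^\infty_tC^{2,\alpha}_x$ norm of a solution is controlled by these bounds and its supremum \cite{Br}.

\section{Noncollapsed shrinkers near a flat cone}

We begin with a Liouville theorem. It is a tensor version of \cite[Theorem 3.1]{LW}.

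\begin{lem}\label{liou}
Let $f=|x|^2/4$, and let $S$ be a symmetric $2$-tensor on $\R^4\setminus\{0\}$ with
\[
\Delta_fS=S,\qquad \dv S=\tfrac12d\tr S=S(\nabla f),\qquad |S|\le C(1+|x|^{-7/2}).
\]
Then $S=0$.
\end{lem}

\begin{proof}
Interior estimates give $\Delta S=O(|x|^{-7/2})$ near $0$. Hence, with derivatives,
\[
S_{ij}=C_{ijl}x^l|x|^{-4}+C_{ij}|x|^{-2}+O(|x|^{-3/2}).
\]
By the first order equations, both explicit terms are trace-free and divergence-free. For the second term this gives $C_{ij}=0$. For the first it gives $C_{ijl}+C_{lji}=2\delta_{il}v_j$ for a vector $v$. Since $C_{ijl}=C_{jil}$, we get $C_{ijl}=\delta_{il}v_j+\delta_{jl}v_i-\delta_{ij}v_l$. The trace $C_{iil}=-2v_l$ vanishes, so $C_{ijl}=0$. The singularity is therefore removable and $S$ is bounded. Integrating $\Delta_fS=S$ against $Se^{-f}$ gives $S=0$.
\end{proof}

For the rest of this section, consider oriented shrinkers in $\mathcal M^*(A)$ that converge to $\R^4/\Gamma$ with $\Gamma\ne\{1\}$. The potentials converge to $|x|^2/4$. Since $0\le R\le f$, the scalar curvature tends to zero uniformly on each set $\{f\le T\}$. Now rescale so that the root bubble has scale $1$, and drop the index. The soliton constant $\lambda$ tends to $0$. Put $D=\lambda^{-1/2}$. We call the neck between the scales $1$ and $D$ the outer neck, and the others inner necks.

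\begin{lem}\label{chart}
Suppose that $\rho^{2+j}|\nabla^jRm|\le C_j\eta$ on a neck, where $\eta$ is a sum of at most two powers of $\rho$ with positive coefficients. Then the neck has a Cartesian chart with $|x|$ comparable to $\rho$ and $|x|^j|\partial^j(g-g_E)|\le C'_j\eta$.
\end{lem}

\begin{proof}
This is the construction of \cite{BKN}. On the universal cover of a dyadic annulus, integrating an almost parallel coframe gives a chart with $g-g_E=O(\eta)$. Averaging over the deck group makes it equivariant. Two consecutive charts differ by $O(\eta)$ from an equivariant rigid motion. This motion fixes the origin, because the group has no fixed vector. Rotate the charts one after another and interpolate on the overlaps.
\end{proof}

\begin{lem}\label{inner}
On an inner neck the hypothesis of Lemma \ref{chart} holds with $\eta=(r_-/\rho)^{1/2}+(\rho/r_+)^{1/2}$.
\end{lem}

\begin{proof}
By \eqref{id1} and interior estimates it suffices to bound $\rho^2|Rm|/\eta$. If its maximum tends to infinity, the maximum points leave both ends of the neck. Rescale there and normalize $Rm$. By \eqref{id1}, the limit is a nonzero tensor on $\R^4\setminus\{0\}$ with harmonic components. It is bounded by $C(|x|^{-5/2}+|x|^{-3/2})$, so it equals $|x|^{-2}T$ with $T$ constant. The second Bianchi identity gives $x\wedge T=0$ for all $x$. Hence $T=0$, a contradiction.
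\end{proof}

\begin{prop}[\textbf{Estimate of $Rc$}]\label{ric}
Let $\varpi$ equal $\rho^{-3/2}$ for $\rho\le1$, $\rho^{-7/2}$ for $1\le\rho\le D$, and $D^{-7/2}$ elsewhere. Then $|Rc|\le C\lambda\varpi$.
\end{prop}

\begin{proof}
We first control the region far from $p$, as in \cite[Lemma 4.2]{LW}. In the original scale, Theorem \ref{pseudo} applies at every point $q$ of $\{f=T\}$ once $T$ is large. Write $g(t)=(1-t)(\phi^t)^*g$. Then $|Rm|(\phi^tq)\le C(1-t)$ and $f(\phi^tq)\le T/(1-t)$. Along these flow lines $|\nabla f|^2=f-R\ge f/2$, so they fill $\{f\ge T\}$. Thus $|Rm|\le C/f$ on this set. By \eqref{id1}, $\Delta_f|Rc|\ge\frac12|Rc|$ on $\{f\ge T'\}$ for a fixed $T'$. So the maximum of $|Rc|$ on $\{f\ge T'\}$ is attained on its boundary.

Return to the scale of the root. The supremum $m$ of $|Rc|/\varpi$ is attained at a point $z$ with $f(z)\le T'$. Suppose that $m/\lambda\to\infty$. Rescale by $\rho(z)$ and divide $Rc$ by its norm at $z$. By \eqref{id1}, a subsequence converges to a nonzero tensor $S$. There are three cases.

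If $z$ leaves both ends of a neck, then $S$ has harmonic components on $\R^4\setminus\{0\}$. It is bounded by $|x|^{-3/2}$ or by $|x|^{-7/2}$, so $S=0$. If $\rho(z)$ is comparable to $D$, then $S=0$ by Lemma \ref{liou}.

Otherwise $S$ lives on a bubble. On the cover of a neck annulus, the Cartesian components of $\nabla f$ have mean zero by equivariance. Hence
\begin{equation}\label{gradf}
|\nabla f|\le C\rho\sup|\nabla^2f|\le C\rho(\lambda+m\varpi)
\end{equation}
on the necks, and by integration on the cores. With the same normalization, $\nabla f$ therefore converges to a vector field $Y$ with $\nabla Y=-S$ and $|Y|\le C\rho^{-1/2}$. By \eqref{id2}, $Y$ is harmonic. So $|Y|$ is subharmonic, tends to $0$ at infinity, and is $o(\rho^{-2})$ at the orbifold points. Thus $Y=0$ and $S=0$. Each case is a contradiction.
\end{proof}

\begin{prop}\label{energy}
The metrics can be changed outside $\{\rho\le D\}$ into metrics $\bar g$ that satisfy the hypotheses of Theorem \ref{tree} with $m_i=\lambda$, and such that $E(\bar g)\le-c\lambda$ for some $c>0$.
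\end{prop}

\begin{proof}
Interior estimates extend Proposition \ref{ric} to all scaled derivatives. On the outer neck, $\nabla^2f=\frac\lambda2g+O(\lambda\rho^{-7/2})$. The argument for \eqref{gradf}, applied to $\nabla f-\frac\lambda2x$, gives $|\nabla f|\ge c\lambda\rho$ for large $\rho\le4D$. By \eqref{alg}, $|Rm|\le C\rho^{-11/2}$ there. Lemma \ref{chart} gives a chart with $g-g_E=O(\rho^{-7/2})$. Cut $g-g_E$ off on $\{D\le\rho\le2D\}$ and attach the flat end. This defines $\bar g$. On the cutoff region, $|Rc(\bar g)|\le CD^{-11/2}\le C\lambda\rho^{-7/2}$.

So $\rho^2|Rc(\bar g)|\le C\lambda\min(\rho^{1/2},\rho^{-3/2})$, with derivatives. Lemmas \ref{chart} and \ref{inner} provide charts on the inner necks. Along a subsequence all charts converge to end charts of the bubbles, and we match them with the convergence maps on compact collars. The hypotheses of Theorem \ref{tree} then hold with $\nu=\frac12$ and $q=\frac32$.

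The metric $\bar g$ is Euclidean at infinity, so $E(\bar g)=\int R(\bar g)\,dv$. Its Einstein tensor $G=Rc-\frac R2\bar g$ is compactly supported and divergence-free, and $\tr G=-R$. Hence, for $Y=\nabla f/\lambda$,
\[
\tfrac12E(\bar g)=\int\la G,\nabla Y-\tfrac12\bar g\ra\,dv=-\frac1\lambda\int_{\rho\le D}\big(|Rc|^2-\tfrac12R^2\big)dv+O(D^{-5}).
\]
Here we used $\nabla Y-\frac12\bar g=O(D^{-7/2})$ on the cutoff region. We have $R/\lambda\le\min(o(1),C\varpi)$ on $\{\rho\le D\}$, and $\varpi^2$ is uniformly integrable there. So $\int_{\rho\le D} R^2=o(\lambda^2)$.

On the root, $Rc/\lambda\to S$ and $Y\to Y_\infty$, with $\nabla Y_\infty=\frac12g-S$. If $S\equiv0$, then $Y_\infty\neq0$ on a dense set, and \eqref{alg} makes the root flat. So $S\not\equiv0$, and $\int_{\rho\le D}|Rc|^2\ge c\lambda^2$.
\end{proof}

\section{Gibbons--Hawking metrics with one reversed center}

The notation of Section 3 is no longer in force. From now on $k$ is large and $\lambda\in[3/k,5/k]$. The constants $c,C>0$ are independent of $k$ and $\lambda$. \emph{We write $a\lesssim b$ if $a\le C(\log k)^Cb$.} The symbols $\partial$, $\Delta_0$, $*$ and $dx$ refer to Euclidean $\R^3$. Between tensors, $*$ denotes a contraction.

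\subsection{The approximate solution}

Let $q_0=0$ and $q_j=(\cos\frac{2\pi j}k,\sin\frac{2\pi j}k,0)$ for $1\le j\le k$. Put $s=\min_{j\ge1}|x-q_j|$ and $\varrho=\min(s,|x|)$. Define
\begin{gather*}
V=\frac1{2k}\sum_{j\ge1}\frac1{|x-q_j|},\qquad U=\frac1{2k|x|},\qquad \Pi=\frac1{2k}\sum_{j\ge1}\frac{q_j}{|x-q_j|},\\
u_*=\frac1{2k}\sum_{j\ge1}|x-q_j|,\qquad u=u_*-\frac{|x|}{2k},\qquad N=V-U .
\end{gather*}
Then $\Delta_0u_*=2V$, $\Delta_0u=2N$, and $\Pi=xV-\partial u_*=xN-\partial u$. Comparing sums with integrals gives, for $|x|\le2$,
\begin{equation}\label{V}
c+\frac1{2ks}\le 2V,\qquad V\le C\log\Big(2+\frac1{s+1/k}\Big)+\frac1{2ks},
\end{equation}
and $\partial u_*=q_j/\pi+o(1)$ on $B_j=\{|x-q_j|\le1/k\}$. Near $0$ we have $V=\frac12+O(|x|^2)$ and $u_*=\frac12+O(|x|^2)$. With $\kappa=1-1/k$, at infinity
\begin{equation}\label{infty}
N=\frac{\kappa}{2|x|}\big(1+O(|x|^{-2})\big),\qquad u=\frac{\kappa|x|}2\big(1+O(|x|^{-2})\big),\qquad \Pi=O(|x|^{-2}).
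\end{equation}
These expansions may be differentiated.

Let $\delta=1/\log k$. Let $\chi$ be a radial cutoff at scale $\delta$, equal to $1$ for $|x|\le\delta$ and to $0$ for $|x|\ge2\delta$. Put $\sigma=2\chi U$ and $H=N+\sigma$. Then $H\ge c(V+U)$, and $H=V+U$ near $0$. Take the circle bundle over $\R^3\setminus\{q_0,\dots,q_k\}$ with period $2\pi/k$ and a connection $\theta$ with $d\theta=*dN$. Set
\[
g_0=H\,dx^2+H^{-1}\theta^2 .
\]
Near each $q_j$, the function $H$ and the form $\pm d\theta$ differ by smooth terms from those of flat $\R^4$. The sign is negative only at $q_0$. So $g_0$ extends smoothly to the manifold $M$ obtained by adding one point over each $q_j$, and $u$ is smooth on $M$. The circle action has $k+1$ fixed points, so $M$ has Euler characteristic $k+1$.

The dihedral group $D_k\subset SO(3)$ of the polygon lifts to isometries of $M$. Together with the circle it generates a compact group $\mathcal G$. \emph{All tensors on $M$ will be $\mathcal G$-invariant.} Their components in the coframe $e^0=H^{-1/2}\theta$, $e^a=H^{1/2}dx^a$ are $D_k$-equivariant functions on $\R^3$. We integrate against $dm=\frac k{2\pi}dv_{g_0}=H\,dx$. Put
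\[
X=\nabla u,\qquad \Theta=\nabla^2u-\tfrac12g_0,\qquad P=\nabla^*\nabla-2Rm .
\]
The formulas for the curvature of a circle bundle give, away from the centers,
\begin{gather}
Rc(g_0)=\frac{\Delta_0\sigma}{2H^2}\Big(e^0e^0-\sum_ae^ae^a\Big)+H^{-3}\,\partial\sigma*\partial(2N+\sigma),\label{Rc0}\\
\Theta_{00}=-\frac12-\frac{\partial u\cdot\partial H}{2H^2},\qquad \tr\Theta=\frac{2N}H-2 .\label{Th00}
\end{gather}

Suppose for the moment that $H=N$, so that the metric is hyperk\"ahler. The forms $\alpha_a=\theta\wedge dx^a-H*dx^a$ are parallel, and the forms $\beta_b=\theta\wedge dx^b+H*dx^b$ have the opposite duality. A trace-free symmetric tensor can be written as $h_{\mu\nu}=\sum\phi_{ab}(\alpha_a)_{\mu\gamma}(\beta_b)_{\nu\gamma}$. Then $|h|^2=4|\phi|^2$ and $h_{00}=\tr\phi$. The operator $P$ corresponds to the Hodge Laplacian on the forms $\sum_b\phi_{ab}\beta_b$. Computing their exterior derivatives, we get for compactly supported $h$
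\begin{equation}\label{D}
\int\la Ph,h\ra dm=4\int|\mathcal D\phi|^2dx,\qquad \mathcal D\phi=(\curl\phi,\ \dv\phi+2b\cdot\phi),\qquad b=\partial\log H .
\end{equation}
Here $\mathcal D$ acts on each row of $\phi$. A direct computation shows that $\Theta$ corresponds to $\phi=-\frac12\partial(\Pi/N)$. It is trace-free and divergence-free, and $P\Theta=0$. All of this applies to $g_0$ on $\{|x|\ge2\delta\}$. It also applies to the model metric with $(H,N,u)$ replaced by $(V,V,u_*)$.

Define the scale $r=\varrho+1/k$ for $|x|\le2$, and $r=|x|^{1/2}$ for $|x|>2$.

\begin{lem}\label{basic}
We have $|\nabla^jRm|\lesssim r^{-2-j}$, $|\nabla^j\Theta|\lesssim r^{-1-j}$ and $|\nabla^jRc|\lesssim k^{-1}r^{-1-j}$, and $Rc=0$ for $|x|\ge2\delta$. Moreover $|\nabla^j\Theta|\le C_jr^{-j}$ for $|x|\le\frac12$, and $|\nabla^j\Theta|+r^2|\nabla^jRm|\le C_j|x|^{-2}r^{-j}$ for $|x|\ge2$.
\end{lem}

\begin{proof}
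We have $|\partial^jH|+|\partial^jN|+|\partial^{j+2}u|\le C_j\varrho^{-j}H$ and $|\partial u|\le1$. On $\{|x|\le\delta\}$ we have $2N+\sigma=2V$. Away from small cores around the centers, the claims now follow from \eqref{V}--\eqref{Th00}. Near $q_j$, $j\ge1$, let $t$ be the value at $q_j$ of the regular part of $N$; it is comparable to $\log k$. In the variable $kt(x-q_j)$, the metric $k^2tg_0$ converges smoothly to Taub--NUT. Near $q_0$, in the variable $kx$, the metric $k^2g_0$ differs from Taub--NUT by $O(k^{-2})$ in every $C^j$ norm. This gives the claims on the cores.
\end{proof}

Fix a small $\epsilon_1>0$. Let $\eta_0\ge0$ be the sum of $k$ congruent radial bump functions of height $1$ and radius $\epsilon_1/(100k)$, centered at the points $(1+\epsilon_1/k)q_j$. Put
\[
\zeta=k^2\eta_0\,\big(e^0e^0-\tfrac14g_0\big).
\]
On the support of $\eta_0$ near $q_j$ we have $\partial V=-\frac{x-q_j}{2ks^3}+O(k)$, and the first term dominates if $\epsilon_1$ is small. So \eqref{Th00} gives
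\begin{equation}\label{pos}
\Theta_{00}\gtrsim k\qquad\text{and}\qquad -\tr\partial(\Pi/V)\gtrsim k\qquad\text{on the support of }\eta_0 .
\end{equation}

\begin{lem}\label{ints}
We have $\|\zeta\|_{L^2(dm)}\lesssim k$ and
\[
\int\la\zeta,\Theta\ra dm\gtrsim k,\qquad \int|\Theta|^2dm=\pi+o(1),\qquad \int\la Rc(g_0),\Theta\ra dm=-\frac{4\pi+o(1)}k .
\]
\end{lem}

\begin{proof}
The support of $\eta_0$ has Euclidean volume $ck^{-2}$, so the first two claims follow from \eqref{V} and \eqref{pos}.

On $\{|x|\ge2\delta\}$, away from the centers, $2|\Theta|^2H=2N|\partial(\Pi/N)|^2=\Delta_0(|\Pi|^2/N)$. The function $|\Pi|^2/N$ has the pole $(2k|x-q_j|)^{-1}$ at each $q_j$ and is $O(|x|^{-3})$ at infinity. The divergence theorem gives the value $\pi+o(1)$, and $\{|x|\le2\delta\}$ contributes $o(1)$.

By \eqref{Rc0}, $|Rc|H\le C/(k|x|)$ on $\{|x|\le\delta\}$, which contributes $O(\delta^2/k)$ to the last integral. On $\{\delta\le|x|\le2\delta\}$ the second term of \eqref{Rc0} also contributes $o(1/k)$. There $H\to\frac12$, $\Theta_{00}\to-\frac12$ and $\tr\Theta\to0$. So the first term contributes $-\int(1+o(1))\Delta_0\sigma\,dx$. Over this shell, $\int\Delta_0\sigma\,dx=4\pi/k$ and $\int|\Delta_0\sigma|\,dx\le C/k$.
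\end{proof}

\subsection{Inequalities on the models}

In this subsection $\|\cdot\|$ is the norm of $L^2(\R^3,dx)$. Let $\Omega=\{|x|\le\frac12\}\cup\{|x|\ge2\}$. We need the Hardy inequality
\begin{equation}\label{hardy}
\|v/s\|\lesssim\|\partial v\| .
\end{equation}
It holds because $\Phi=\sum_{j\ge1}|x-q_j|^{-1+1/\log k}$ satisfies $-\Delta_0\Phi\ge c(\log k)^{-2}s^{-2}\Phi$, as one sees by comparing sums with integrals.

\begin{prop}\label{model}
Let $\phi$ be a smooth, compactly supported, $D_k$-equivariant matrix field on $\R^3$.
\begin{itemize}
\item[(a)] If $\mathcal D$ is defined by the potential $\frac12+U$, then $\|\phi/|x|\|\le C\|\mathcal D\phi\|$.
\item[(b)] If $\mathcal D$ is defined by $V$, there is $t\in\R$ such that $\phi'=\phi-t\,\partial(\Pi/V)$ satisfies
\[
\|\phi'/|x|\|_{L^2(\Omega)}\le C\|\mathcal D\phi\|,\qquad \|\phi'/s\|_{L^2(|x|\le2)}\lesssim\|\mathcal D\phi\| .
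\]
\end{itemize}
\end{prop}

\begin{proof}
Let $\mathsf V$ be either potential, and $b=\partial\log\mathsf V$. Since $\dv b=-|b|^2$, we have $\||b|v\|\le2\|\partial v\|$ for all $v$. Write $\phi=\phi_0+\partial w$, where the rows of $\phi_0$ are divergence-free and $w$ is smooth, equivariant, $\R^3$-valued and $O(|x|^{-2})$. Then $\|\partial\phi_0\|=\|\curl\phi\|$. So $\phi_0$ satisfies all the required bounds, by the usual Hardy inequality and \eqref{hardy}. Moreover
\[
G:=\Delta_0w+2b\cdot\partial w=\mathsf V^{-1}\Delta_0(\mathsf Vw)\qquad\text{satisfies}\qquad\|G\|\le C\|\mathcal D\phi\| .
\]
By equivariance, $w(0)=0$ and $w(q_j)=t_1q_j$ for some $t_1$. Put $\Psi=\mathsf Vw$ in case (a), and $\Psi=Vw-t_1\Pi$ in case (b). Then $\Psi$ is bounded and decays. So $\Delta_0\Psi=\mathsf VG$ across the centers, and $\Psi$ is the Newton potential of this function.

By Minkowski's inequality, the mean of $\mathsf V^2$ over any ball is at most $C$ times its infimum there, since this holds for each summand of $\mathsf V$. Hence $\mathsf V^{-2}$ is an $A_2$ weight with a uniform constant, and $\|\mathsf V^{-1}\partial^2\Psi\|\le C\|G\|$. Put $\Xi=\mathsf V^{-1}\partial\Psi$. Integrating by parts and using $\Delta_0\mathsf V^{-1}\ge0$, we obtain
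\begin{equation}\label{Xi}
\|\partial\Xi\|\le\|\mathsf V^{-1}\partial^2\Psi\|\le C\|G\| .
\end{equation}
The boundary terms vanish because $\partial\Psi=O(|x-q_j|^{-1})$ at the centers and $\partial\Psi=O(|x|^{-3})$ at infinity.

(a) Here $\partial w=\Xi-w\otimes b$ and $|b|\le1/|x|$. The potential is radial, and $\Psi$ has mean zero on spheres by equivariance. The Poincar\'e inequality on spheres gives $\|w/|x|^2\|\le\|\Xi/|x|\|$. Now use \eqref{Xi}.

(b) The means of $\Psi$ over the balls $B_j$ have equal length. Averaging the Newton potential over all these balls bounds this length by
\[
C\int|G|\,V\min(V,\log k)\,dx\le C\|G\|,
\]
where we used \eqref{V}. The means of $\Psi$ and $\partial u_*$ over $B_j$ are multiples of $q_j$, and the latter is $q_j/\pi+o(1)$. So there is $t_2$ with $|t_2|\le C\|G\|$ such that $\tilde\Psi=\Psi-t_2\partial u_*$ has mean zero on every $B_j$. Take $t=t_1-t_2$. Since $\Pi/V=x-\partial u_*/V$,
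\begin{equation}\label{two}
\phi'-\phi_0=\partial(\Psi/V)+t_2\,\partial(\Pi/V)=t_2\,\mathrm{Id}+\partial(\tilde\Psi/V).
\end{equation}

On $\Omega$ we use the first expression. There $|b|/V\le C$ and $|\partial(\Pi/V)|\le C(1+|x|)^{-2}$. By Hardy's inequality at each center, $\|\Psi/|x|\|\le2\|V\Xi\|\le2\|\partial\Xi\|$. With \eqref{Xi} this proves the first estimate.

On $\{|x|\le2\}$ we use the second expression. Since $|\partial^2u_*|\le CV$, \eqref{hardy} and \eqref{Xi} give $\|\partial\tilde\Psi/(Vs)\|\lesssim\|G\|$ on this ball. As $|b|\le1/s$, it remains to bound $\|\tilde\Psi/(Vs^2)\|$. By \eqref{V}, we may replace $1/V$ by $\mathsf m=\min(1,ks)$ in both norms. So it suffices to prove
\[
\|\mathsf m\tilde\Psi/s^2\|\le C\|\mathsf m\,\partial\tilde\Psi/s\|
\]
on the convex set of points of $\{|x|\le2\}$ whose nearest vertex is $q_j$. On $B_j$ this is Hardy's inequality for a function of mean zero. Outside $B_j$, the one-dimensional Hardy inequality along the rays from $q_j$ gives
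\[
\int|\tilde\Psi|^2s^{-4}\le C\int|\partial\tilde\Psi|^2s^{-2}+Ck^3\int_{\partial B_j}|\tilde\Psi|^2 .
\]
The last term is at most $Ck^2\int_{B_j}|\partial\tilde\Psi|^2$, by the trace and Poincar\'e inequalities.
\end{proof}

\section{Deformation to a soliton}

\subsection{The linear problem}

Put $f_0=\lambda u$ and $(h,h')=\int\la h,h'\ra e^{-f_0}dm$. Fix a bump function $\eta_1\ge0$ supported in $(1,2)$, and set
\[
Y=k^{-3/2}\eta_1(u/k)X,\qquad \xi=\Lie_Yg_0,\qquad
\mathbf Lh=Ph+\lambda\nabla_Xh+(h,\zeta)\zeta+(h,\xi)\xi .
\]
Let $\mathcal H$ be the Hilbert space with norm $\|h\|_{\mathcal H}^2=\int(|\nabla h|^2+r^{-2}|h|^2)e^{-f_0}dm$.

\begin{prop}[\textbf{Coercivity}]\label{coer}
$\|h\|^2_{\mathcal H}\lesssim(\mathbf Lh,h)$.
\end{prop}

\begin{proof}
By density we may assume that $h$ has compact support away from the centers. In terms of frame components, put
\[
I(h)=\int\big(|\partial h|^2+\varrho^{-2}|h|^2\big)e^{-f_0}dx,\qquad J(h)=\int_\Omega|x|^{-2}|h|^2e^{-f_0}dx .
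\]
Then $\|h\|_{\mathcal H}^2\lesssim I(h)$. We have $(\mathbf Lh,h)=\Q(h)+(h,\zeta)^2+(h,\xi)^2$, where
\begin{align}
\Q(h)&=\int\big(|\nabla h|^2-2Rm(h,h)\big)e^{-f_0}dm\notag\\
&=\int\big(|\partial h|^2+E_1*h*\partial h+E_2*h*h\big)e^{-f_0}dx .\label{Qf}
\end{align}
Here $E_j=O(\varrho^{-j})$ is a universal polynomial in the first two derivatives of $H$ and $N$, divided by $H$. Write $h=h^\circ+\tau g_0$ with $h^\circ$ trace-free. By Lemma \ref{basic}, $\Q(h)$ equals $\Q(h^\circ)+4\int|\partial\tau|^2e^{-f_0}dx$ up to an error $\lesssim k^{-1}I(h)$.

\emph{The trace-free part.} Choose radial cutoffs with $\chi_1^2+\chi_2^2+\chi_3^2=1$ and $|\partial\chi_i|\le C/(|x|\log k)$, supported in
\[
\{|x|\le k^{-1/4}\},\qquad\{k^{-1/2}\le|x|\le k^{1/2}\},\qquad\{|x|\ge k^{1/4}\}.
\]
Put $h_i=\chi_ih^\circ$. On these three regions we compare $(H,N)$ with the models
\[
\big(\tfrac12+U,\,-U\big),\qquad (V,V),\qquad \big(\tfrac\kappa{2|x|},\tfrac\kappa{2|x|}\big).
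\]
The coefficients $E_j$ change by $O(k^{-1/2}\varrho^{-j})$. On the first two regions we also replace $e^{-f_0}=1+O(k^{-1/2})$ by $1$. If $\Q_i$ are the resulting forms, then
\begin{equation}\label{IMS}
\Q(h^\circ)\ge\sum\Q_i(h_i)-Ck^{-1/2}I(h^\circ)-C(\log k)^{-2}J(h^\circ).
\end{equation}
Let $S=\sum\Q_i(h_i)+(h,\zeta)^2$. We claim that
\begin{equation}\label{claim}
J(h^\circ)\le CS,\qquad I(h^\circ)\lesssim S .
\end{equation}
By \eqref{Qf}, it suffices to bound the zeroth order terms.

The first model is Taub--NUT with $\theta$ reversed, so \eqref{D} and Proposition \ref{model}(a) apply to $h_1$.

The third model is a flat cone, and $e^{-f_0}$ is comparable to a radial weight. Lift $h_3$ to $\C^2$. Its mean over a sphere is a constant trace-free Hermitian form, invariant under $D_k$. These forms make up the standard representation of $SO(3)$, so the mean is zero. The Poincar\'e inequality on $S^3$ gives $J(h_3)\le C\Q_3(h_3)$.

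For $h_2$, write its matrix as $\phi'+t\,\partial(\Pi/V)$ by Proposition \ref{model}(b). The contribution of $\phi'$ to $(h,\zeta)$ is $\lesssim\|\phi'/s\|_{L^2(|x|\le2)}$. So \eqref{pos} gives $|t|\lesssim k^{-1}S^{1/2}$. On $\{|x|\le2\}$ we have $|\partial(\Pi/V)|\le C/(s+1/k)$, hence $\|\partial(\Pi/V)/s\|_{L^2(|x|\le2)}\le Ck$. Also $\|\partial(\Pi/V)/|x|\|_{L^2(\Omega)}\le C$. This proves \eqref{claim}.

By \eqref{IMS} and \eqref{claim}, $\Q(h^\circ)+(h,\zeta)^2\ge S/2$ for large $k$.

\emph{The trace.} Let $\bar\tau$ be the mean of $\tau$ over $\{k\le|x|\le2k\}$. The weight $e^{-f_0}$ is comparable to $e^{-\lambda\kappa|x|/2}$. The Poincar\'e inequality on this shell and the one-dimensional Hardy inequality along rays give
\[
\int|x|^{-2}(\tau-\bar\tau)^2e^{-f_0}dx\le C\int|\partial\tau|^2e^{-f_0}dx .
\]
Integration by parts gives $(g_0,\xi)=2\lambda\int\la X,Y\ra e^{-f_0}dm\ge ck^{1/2}$. Also $(h',\xi)^2\le CJ(h')$ for every $h'$. Therefore
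\[
k\bar\tau^2\le C\Big((h,\xi)^2+J(h^\circ)+\int|\partial\tau|^2e^{-f_0}dx\Big).
\]
Since $\int|x|^{-2}e^{-f_0}dx\le Ck$, the right side controls $\int|x|^{-2}\tau^2e^{-f_0}dx$. Applying \eqref{hardy} to a cutoff of $\tau$, we see that it controls $I(\tau g_0)$ up to a power of $\log k$. Together with \eqref{claim}, this proves the proposition.
\end{proof}

Define the weight
\[
\omega=(|x|+1/k)^{-1/2}+k^{-1/2}.
\]
Let $\|h\|_{\mathcal X}$ be the supremum over $M$ of $\omega^{-1}$ times the local $C^{2,1/2}$ norm of $h$ at scale $r$. Let $\|F\|_{\mathcal Y}$ be the supremum of $r^2\omega^{-1}$ times the local $C^{0,1/2}$ norm of $F$ at scale $r$. Then $\|\zeta\|_{\mathcal Y}+\|\xi\|_{\mathcal Y}\lesssim1$.

\begin{prop}\label{inv}
For every $F\in\mathcal Y$ there is a unique $h\in\mathcal X$ with $\mathbf Lh=F$, and $\|h\|_{\mathcal X}\lesssim\|F\|_{\mathcal Y}$.
\end{prop}

\begin{proof}
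Summing over dyadic shells gives $\int\omega^2r^{-2}e^{-f_0}dm\lesssim1$. So $\mathcal X\subset\mathcal H$ and $|(F,h)|\lesssim\|F\|_{\mathcal Y}\|h\|_{\mathcal H}$. Let $\|F\|_{\mathcal Y}=1$. By Proposition \ref{coer} there is a unique solution in $\mathcal H$, and $\|h\|_{\mathcal H}\lesssim1$. Moving the two rank one terms to the right, we have $Ph+\lambda\nabla_Xh=F'$ with $\|F'\|_{\mathcal Y}\lesssim1$.

On $\{|x|\le100k\}$, Lemma \ref{basic} bounds the curvature and the drift on balls of radius $r(\log k)^{-C}$. The mean value inequality and the Schauder estimates hold on such balls with uniform constants; for the latter, pull back by the exponential map. The $dm$-volume of such a ball is $\gtrsim r^3$ for $|x|\le2$, and $\gtrsim r^4$ for $|x|\ge2$. Near the polygon, the ball also has at least $c/r$ disjoint images under $D_k$. In every case, the mean of $|h|^2$ over the ball is $\lesssim\omega^2\|h\|_{\mathcal H}^2$. This gives the required bound on $\{|x|\le100k\}$.

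On $\{u\ge k\}$ we have $\Delta u=2$, $|\nabla u|^2=u+O(u^{-1})$ and $|Rm|\le Cu^{-3}$. So $\beta=2-k/u$ satisfies
\[
-\Delta_{f_0}\beta-C|Rm|\beta\ge1/u,\qquad\text{while}\qquad -\Delta_{f_0}|h|-C|Rm||h|\le|F'|\lesssim k^{-1/2}/u .
\]
Since $h\in\mathcal H$, we may test the inequality for $|h|/\beta$ against its excess over a constant. This gives $|h|\lesssim k^{-1/2}$ on $\{u\ge k\}$.

Finally, by \eqref{infty}, for $|x|\ge2$ the frame components satisfy
\[
-H^{-1}\Delta_0h+\lambda x\cdot\partial h=F'+O(1)*\partial h+O(|x|^{-1})*h ,
\]
with corresponding bounds on the derivatives of the coefficients. For $\ell\ge50k$ consider
\[
\tilde h(y,t)=h\Big(\frac{\ell y}{1-\lambda\ell t}\Big),\qquad \tfrac12\le|y|\le2,\quad -1\le t\le0 .
\]
This only involves points with $|x|\ge ck$. The drift becomes $\partial_t$, and $\tilde h$ solves a uniformly parabolic system with scalar principal part. Its coefficients are bounded in $L^\infty_tC^{1/2}_y$, and its right side is $\lesssim k^{-1/2}$ in that norm. The estimate of \cite{Br}, with interpolation for the lower order terms, gives the required bound at $|x|=\ell$.
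\end{proof}

\subsection{The nonlinear problem}

For $g=g_0+h$, let $W^l=-g^{ij}(\Gamma_{ij}^l(g)-\Gamma_{ij}^l(g_0))$ be the DeTurck field. Consider the equation
\begin{equation}\label{eq}
2Rc(g)+\Lie_Zg-\lambda g+a\zeta=0,\qquad Z=\lambda X+W+(h,\xi)Y,\qquad a=(h,\zeta).
\end{equation}
A solution is a shrinking soliton if $a=0$. Since $\nabla X=\frac12g_0+\Theta$, the equation expands to
\begin{equation}\label{exp}
2Rc(g_0)+2\lambda\Theta+\mathbf Lh+\mathcal R(h)+Q(h)=0 .
\end{equation}
Here $\mathcal R(h)=Rc(g_0)*h+\lambda\Theta*h+(h,\xi)\Lie_Yh$. The remainder $Q(h)$ of $2Rc(g)+\Lie_Wg$ has the form $h*\nabla^2h+\nabla h*\nabla h+Rm*h*h$, with coefficients smooth in $h$.

\begin{prop}\label{fix}
For each $\lambda\in[3/k,5/k]$, equation \eqref{eq} has a smooth solution with $\|h\|_{\mathcal X}\lesssim k^{-1}$. The number $a=a(\lambda)$ depends continuously on $\lambda$.
\end{prop}

\begin{proof}
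By Lemma \ref{basic}, $\|Rc(g_0)+\lambda\Theta\|_{\mathcal Y}\lesssim k^{-1}$. Since $\omega\le2k^{1/2}$, the Lipschitz constant of $\mathcal R+Q\colon\mathcal X\to\mathcal Y$ on the ball $\|h\|_{\mathcal X}\le k^{-3/4}$ is $\lesssim k^{-1/4}$. By Proposition \ref{inv} and the contraction principle, there is exactly one solution in this ball. It satisfies the stated bound, and it is smooth by elliptic regularity. If $\lambda_i\to\lambda$, the solutions subconverge in $C^2_{loc}$ to a solution in the same ball. Uniqueness then gives continuity.
\end{proof}

\begin{prop}[\textbf{Balancing}]\label{bal}
The solution satisfies
\[
(1+o(1))\,a(\lambda)\int\la\zeta,\Theta\ra dm=\frac{8\pi}k-2\pi\lambda+o(1/k).
\]
In particular, $a(\lambda)=0$ for some $\lambda\in(3/k,5/k)$.
\end{prop}

\begin{proof}
All integrals and $L^2$ norms are taken with respect to $dm$. Let $\psi$ be a radial cutoff equal to $1$ on $\{2k^{-1/2}\le|x|\le k^{1/4}\}$ and supported in $\{k^{-1/2}\le|x|\le2k^{1/4}\}$. Let $\mathcal T$ be the $\frac14$-neighborhood of the unit circle. Let $\eta$ be a fixed cutoff supported in $\mathcal T$ and equal to $1$ near the circle. We integrate \eqref{exp} against $\psi\Theta$. Note that $Y=0$ on the support of $\psi$.

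\emph{Step 1: the terms that can be estimated directly.} We have $P\Theta=0$ for $|x|\ge2\delta$. On $\{k^{-1/2}\le|x|\le2\delta\}$, comparison with the model $(V,V,u_*)$ gives $|P\Theta|\le Ck^{-1}|x|^{-3}$. Using $|h|\lesssim k^{-1}\omega$ and Lemma \ref{basic}, we find
\[
\Big|\int\la Ph,\psi\Theta\ra\Big|\le\int|h|\,|P(\psi\Theta)|\lesssim k^{-5/4}.
\]
The largest contribution comes from the inner cutoff. The same bounds show that $\lambda\nabla_Xh$ and $\mathcal R(h)$ contribute $\lesssim k^{-2}$, and that $\int(\psi-\eta)|Q||\Theta|\lesssim k^{-2}$. By Lemma \ref{ints},
\begin{equation}\label{red}
a\int\la\zeta,\Theta\ra+2\pi\lambda-\frac{8\pi}k+\int\la Q,\eta\Theta\ra=o(1/k).
\end{equation}
Pointwise bounds do not suffice for the last integral, so we use the Bianchi identity. Put $e=k^{-1}+\|a\zeta\|_{L^2}$. On $\mathcal T$ the metric $g_0$ is Ricci-flat, and
\[
|\nabla^jh|\lesssim k^{-1}r^{-j}\ \ (j\le2),\qquad |\Theta|\lesssim r^{-1},\qquad |X|\le C,\qquad \int_{\mathcal T}r^{-2}\lesssim1 .
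\]

\emph{Step 2: an $L^2$ bound for $Rc(g)$.} On $\mathcal T$, equation \eqref{eq} says that $2Rc(g)+\Lie_Wg=F$, where $F=-a\zeta-\lambda(\Lie_Xg-g)$. We have $\|F\|_{L^2(\mathcal T)}\lesssim e$. The Bianchi identity for $g$ gives
\[
\Delta_gW+Rc_g(W)=\dv_gF-\tfrac12d\tr_gF .
\]
Integrate this against $\eta^2W$. Since $|Rc(g)|\lesssim k^{-1}r^{-2}$, the Ricci term is absorbed by \eqref{hardy}. Where $\eta\ne1$, we have $|W|+|\nabla W|\lesssim k^{-1}$. Hence
\begin{equation}\label{L2}
\|\nabla W\|_{L^2(\mathcal T)}+\|W/r\|_{L^2(\mathcal T)}+\|Rc(g)\|_{L^2(\mathcal T)}\lesssim e .
\end{equation}

\emph{Step 3: the quadratic term.} Let $Rc'(h)$ and $W'$ be the linearizations of $Rc(g)$ and $W$. On $\mathcal T$,
\[
Q=2Q_1+\Lie_Wh+\Lie_{W-W'}g_0,\qquad Q_1=Rc(g)-Rc'(h),\qquad |Q_1|\lesssim k^{-2}r^{-2}.
\]
By \eqref{L2}, $|\int\la\Lie_Wh,\eta\Theta\ra|\lesssim k^{-1}e$. Since $\dv\Theta=0$, the integral $\int\la\Lie_{W-W'}g_0,\eta\Theta\ra$ reduces to a term supported where $d\eta\ne0$, which is $\lesssim k^{-2}$.

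For $Q_1$, write $\hat S=S-\frac12(\tr S)g_0$. The Bianchi identity for $g$ states that
\[
\int\big\la Rc(g)-\tfrac12R(g)g,\ \Lie_{\eta X}g\big\ra_g\,dv_g=0 .
\]
Replace $g$ by $g_0$ everywhere except inside $Rc(g)$. The error is a pairing of $Rc(g)$ with a tensor of size $\lesssim k^{-1}r^{-1}$, so it is $\lesssim k^{-1}e$ by \eqref{L2}. The linearized identity is $\int\la\widehat{Rc'(h)},\Lie_{\eta X}g_0\ra=0$. Subtracting, we get $|\int\la\hat Q_1,\Lie_{\eta X}g_0\ra|\lesssim k^{-1}e$. Now $\Lie_{\eta X}g_0=2\eta\Theta+O(1)$, the tensor $\Theta$ is trace-free, and $\int_{\mathcal T}|Q_1|\lesssim k^{-2}$. So $|\int\la Q_1,\eta\Theta\ra|\lesssim k^{-1}e$.

Altogether, by Lemma \ref{ints},
\[
\Big|\int\la Q,\eta\Theta\ra\Big|\lesssim k^{-1}e\lesssim k^{-2}+k^{-1}|a|\int\la\zeta,\Theta\ra .
\]
Inserting this in \eqref{red} proves the formula. It shows that $a(3/k)>0>a(5/k)$.
\end{proof}

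\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{T1}]
Suppose that a sequence in $\mathcal M^*(A)$ has distance tending to zero from cones $\R^4/\Gamma_i$. By Theorem \ref{bubble}, a subsequence converges to a four-dimensional orbifold. So the orders of the groups $\Gamma_i$ are bounded, and the limit is a flat cone. We may pass to orientation covers. This does not decrease the entropy, and the new limit is a flat orbifold shrinker, hence again a flat cone \cite[Theorem 3.6]{LW}.

If the limit is $\R^4$, the convergence is smooth and $\mu\to0$. This contradicts the entropy gap for non-flat shrinkers \cite{Yo,LW2}. Otherwise Section 3 applies. Proposition \ref{energy} gives $E(\bar g)\le-c\lambda$, while Theorem \ref{tree} gives $E(\bar g)=o(\lambda)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $L\ge1$, and suppose that $\inf_{B(p,L)}R\to0$ along a sequence in $\mathcal M^*(A)$. We have $R\ge0$ and $\Delta_fR\le R$. On balls of bounded radius, \eqref{shr} and the bound on $|\nabla f|$ give uniform doubling and Poincar\'e constants, hence a uniform weak Harnack inequality. So the scalar curvature of the limit orbifold vanishes on an open set. By \cite[Theorem 3.6]{LW} the limit is a flat cone, contrary to Theorem \ref{T1}.

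Thus $R\ge c(A,L)$ on $B(p,L)$, and $f\ge f(p)=R(p)\ge c(A)$. The set $\{f\le9\}$ lies in a ball of fixed radius, so $R\ge c(f^{-1}+4f^{-2})$ there for some $c=c(A)$. The maximum principle argument of \cite{CLY}, as used for \cite[Theorem 1.2(c)]{LW}, extends this inequality to $\{f\ge9\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Take $\lambda$ from Proposition \ref{bal}. Then $2Rc(g)+\Lie_Zg=\lambda g$. Since $|h|\lesssim k^{-1/2}$, the metric $g$ is complete. Its curvature is $O(r^{-2})$, hence decays quadratically, and $Z$ grows at most linearly. By Theorem \ref{naber}, $g_k=\lambda g$ is a Ricci shrinker on $M_k=M$. It is not flat, since its Euler characteristic is $k+1$. So $R>0$.

By averaging, we may take the potential $f$ to be $\mathcal G$-invariant. Then $Z-\nabla^gf$ is an invariant Killing field. It vanishes at the point over $q_0$. Its derivative there commutes with the circle, so it lies in $\mathfrak u(2)$. It also commutes with the lift of $D_k$, so it lies in the center of $\mathfrak u(2)$. Hence $Z-\nabla^gf$ is a multiple of the generator of the circle action, and $\nabla^gf$ is the component of $Z$ orthogonal to the orbits.

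On $\{|x|\ge k^{1/2}\}$, the bound $\|h\|_{\mathcal X}\lesssim k^{-1}$ gives $|Z-\lambda X|=o(\lambda|X|)$ and $|R(g)|\lesssim k^{-1}\omega r^{-2}$. So there, with respect to $g_k$,
\begin{equation}\label{out}
|\nabla f|^2=(1+o(1))\lambda u,\qquad R\lesssim k^{-3/4},\qquad f=R+|\nabla f|^2=(1+o(1))\lambda u .
\end{equation}
In particular, $p_k$ lies in the set $K=\{|x|\le k^{1/2}\}$.

We have $H\le1/|x^3|$, where $x^3$ is the vertical coordinate. Following vertical lines to $\partial K$, we see that $K$ has $g_0$-diameter at most $Ck^{1/4}$. So its $g_k$-diameter is at most $Ck^{-1/4}$. The function $\sqrt f$ is $\frac12$-Lipschitz, so $R\le f\le Ck^{-1/2}$ on $K$. With \eqref{out}, this proves (b).

The Gibbons--Hawking metric with potential $\kappa/(2|x|)$ and period $2\pi/k$ is $\C^2/\Z_{k-1}$. By \eqref{infty}, outside $K$ its connection differs from $\theta$ by $O(|x|^{-3})$ in a suitable gauge. So $(M\setminus K,g_k)$ is $(1+o(1))$-bi-Lipschitz to the complement of a ball of radius $O(k^{-1/4})$ about the vertex of this cone. Since the diameter of $K$ tends to zero, (a) follows.

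Finally, \eqref{infty} and \eqref{out} give
\[
e^\mu=(1+o(1))\frac{\lambda^2}{16\pi^2}\cdot\frac{2\pi}k\int_{\R^3}\frac{e^{-\lambda|x|/2}}{2|x|}\,dx=\frac{1+o(1)}k ,
\]
because $K$ contributes $O(k^{-2})$. This is (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C4}]
The shrinkers $M_k\times\R^{n-4}$ are not flat, and their scalar curvature tends to zero uniformly. This disproves Conjecture 6.3.

Let $n=4l$. The products of $l$ copies of $M_k$ converge to $(\C^2/S^1)^l=\C^{2l}/T^l$. Put $m=k^l+1$, and let $\Gamma_k\subset T^l$ be generated by
\[
\big(e^{2\pi i/m},\ e^{2\pi ik/m},\ \dots,\ e^{2\pi ik^{l-1}/m}\big).
\]
This group acts freely on $S^{n-1}$, because $k$ and $m$ are coprime. The first $l$ digits of $j/m$ in base $k$ can be prescribed by the choice of $j$, so $\Gamma_k$ is $O(1/k)$-dense in $T^l$. Hence the cones $\R^n/\Gamma_k$ also converge to $\C^{2l}/T^l$. This disproves Conjecture 6.1.
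\end{proof}

\section{Further questions}

Theorem \ref{T3} shows that the best constant in Theorem \ref{T2} tends to zero at least exponentially in $A$. Our proof of the lower bound is not effective.

\begin{quest}
How fast do the best constants in Theorems \ref{T1} and \ref{T2} decay as $A\to\infty$?
\end{quest}

Both arguments are four-dimensional, and products of our examples reach flat cones only in dimensions divisible by four.

\begin{quest}
Does Conjecture 6.1 of \cite{LW} fail when $n\equiv2\pmod4$ and $n\ge6$? Does Theorem \ref{T1} hold in all dimensions?
\end{quest}

\begin{thebibliography}{LLW}
\small
\bibitem[AK]{AK} S.~Angenent, D.~Knopf, \emph{Ricci solitons, conical singularities, and nonuniqueness}, Geom. Funct. Anal. 32 (2022).
\bibitem[BKN]{BKN} S.~Bando, A.~Kasue, H.~Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).
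\bibitem[Bi]{Bi} O.~Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. 192 (2013).
\bibitem[BH]{BH} O.~Biquard, H.-J.~Hein, \emph{The renormalized volume of a 4-dimensional Ricci-flat ALE space}, J. Differential Geom. 123 (2023).
\bibitem[Br]{Br} A.~Brandt, \emph{Interior Schauder estimates for parabolic differential- (or difference-) equations via the maximum principle}, Israel J. Math. 7 (1969).
\bibitem[BK]{BK} S.~Brendle, N.~Kapouleas, \emph{Gluing Eguchi--Hanson metrics and a question of Page}, Comm. Pure Appl. Math. 70 (2017).
\bibitem[BY]{BY} R.~Buzano, L.~Yudowitz, \emph{Bubble-tree convergence and local diffeomorphism finiteness for gradient Ricci shrinkers}, arXiv:2206.06791.
\bibitem[CZ]{CZ} P.-Y.~Chan, Y.~Zhang, \emph{Rigidity and gap theorems for Ricci shrinkers}, arXiv:2605.08884.
\bibitem[CLY]{CLY} B.~Chow, P.~Lu, B.~Yang, \emph{Lower bounds for the scalar curvatures of noncompact gradient Ricci solitons}, C. R. Math. Acad. Sci. Paris 349 (2011).
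\bibitem[CS]{CS} A.~C.-P.~Chu, D.~Stern, \emph{A variational construction for Einstein metrics on connected sums of $S^2\times S^2$}, arXiv:2610.29882.
\bibitem[CF]{CF} R.~Coifman, C.~Fefferman, \emph{Weighted norm inequalities for maximal functions and singular integrals}, Studia Math. 51 (1974).
\bibitem[DO]{DO} A.~Deruelle, T.~Ozuch, \emph{Orbifold singularity formation along ancient and immortal Ricci flows}, arXiv:2410.16075.
\bibitem[Fo]{Fo} L.~Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differential Geom. 112 (2019).
\bibitem[GH]{GH} G.~Gibbons, S.~Hawking, \emph{Gravitational multi-instantons}, Phys. Lett. B 78 (1978).
\bibitem[HM]{HM} R.~Haslhofer, R.~M\"uller, \emph{A compactness theorem for complete Ricci shrinkers}, Geom. Funct. Anal. 21 (2011); \emph{A note on the compactness theorem for 4d Ricci shrinkers}, Proc. Amer. Math. Soc. 143 (2015).
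\bibitem[LLW]{LLW} H.~Li, Y.~Li, B.~Wang, \emph{On the structure of Ricci shrinkers}, J. Funct. Anal. 280 (2021).
\bibitem[LS]{LS} M.~Li, S.~Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.
\bibitem[LW]{LW} Y.~Li, B.~Wang, \emph{The rigidity of Ricci shrinkers of dimension four}, arXiv:1701.01989.
\bibitem[LW2]{LW2} Y.~Li, B.~Wang, \emph{Heat kernel on Ricci shrinkers}, Calc. Var. Partial Differential Equations 59 (2020).
\bibitem[MW]{MW} O.~Munteanu, J.~Wang, \emph{Geometry of shrinking Ricci solitons}, Compos. Math. 151 (2015).
\bibitem[Na]{Na} A.~Naber, \emph{Noncompact shrinking four solitons with nonnegative curvature}, J. Reine Angew. Math. 645 (2010).
\bibitem[O1]{O1} OpenAI, \emph{Path selection and an elliptic inequality on degenerating Ricci-flat trees}, preprint, September 2026, github.com/openai/math.
\bibitem[O2]{O2} OpenAI, \emph{Bounded scalar curvature and smooth extension of four-dimensional Ricci flow}, preprint, September 2026, github.com/openai/math.
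\bibitem[Oz1]{Oz1} T.~Ozuch, \emph{Integrability of Einstein deformations and desingularizations}, Comm. Pure Appl. Math. 77 (2024).
\bibitem[Oz2]{Oz2} T.~Ozuch, \emph{Positive Einstein metrics on infinitely many four-manifolds}, arXiv:2610.08052.
\bibitem[Yo]{Yo} T.~Yokota, \emph{Perelman's reduced volume and a gap theorem for the Ricci flow}, Comm. Anal. Geom. 17 (2009); addendum, ibid. 20 (2012).
\bibitem[Zh]{Zh} J.~Zhang, \emph{Some uniform estimates for K\"ahler--Ricci shrinkers}, arXiv:2608.30779.
\end{thebibliography}

\end{document}
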